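\documentclass{article}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}{Notation}
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qb}{\bar{\mathbb{Q}}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\vt}{\vartheta}
\newcommand{\ee}{\mathbf{e}}

\begin{document}

\title{Filtered $(\varphi,N)$-modules near a modular form come from geometry}
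\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\Qp$ and let $f$ be a newform of any level and any weight at least three. We prove that every small change of the Hodge filtration of $\rho_f|_{G_K}$ gives a representation which occurs in the \'etale cohomology of a variety over $K$. For large $p$ it follows that the local analogue of the Fontaine--Mazur conjecture holds on an open dense subset of each special or supercuspidal family of two-dimensional representations of $G_{\Qp}$ in these weights.
\end{abstract}

\section{Introduction}

Let $p$ be a prime and $K$ a finite extension of $\Qp$. We call a $p$-adic representation of $G_K$ \emph{geometric} if it is a subquotient of $H^i(X_{\bar K},\Qp)$ for some smooth variety $X$ over $K$. For a representation with coefficients in a finite extension $E$ of $\Qp$, the term refers to the underlying $\Qp$-representation. A geometric representation is de Rham, and its Frobenius eigenvalues are Weil numbers. The local analogue of the Fontaine--Mazur conjecture asks whether the converse holds, up to a Tate twist, when Frobenius is semisimple.

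Dousmanis \cite{Dou} listed the weakly admissible filtered modules of rank two for every $K$, and raised the problem of deciding which of them come from geometry. His list contains continuous families in which Frobenius is constant and only the filtration moves. These include the families indexed by an $\mathcal L$-invariant and, when $K\neq\Qp$, crystalline families with a fixed characteristic polynomial. Suppose that the filtration jumps at $0$ and $k$. For $k=1$ one can move it by deforming an abelian variety. For $k\geq2$, Griffiths transversality prevents it from moving in a family of motives of rank two, and modular forms supply only countably many points. We show that each of these points has a whole neighbourhood of geometric ones.

We write $\rho_f$ for the representation attached to a newform $f$, normalized to occur in the cohomology of the modular curve.

\begin{theorem}\label{A}
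Let $p$ be any prime, $K$ any finite extension of $\Qp$, and $f$ a cuspidal newform of weight $k+1\geq3$ and any level. Let $E$ be any finite coefficient field for $\rho_f$. Every Galois-stable filtration of the $(\varphi,N,G_K,E)$-module $D_{pst}(\rho_f|_{G_K})$ which has the type of the Hodge filtration, and is sufficiently close to it, is weakly admissible. The corresponding representation is a subquotient of $H^k(X_{\bar K},\Qp)$ for a smooth $k$-dimensional variety $X$ over $K$.
\end{theorem}

Now let $K=\Qp$, and let $D$ be a $(\varphi,N,G_{\Qp},E)$-module of rank two which is special ($N\neq0$) or supercuspidal (absolutely irreducible). The weakly admissible filtrations of $D$ with jumps $0,k$, when there are any, form a line $\mathcal X_D$. This line is affine in the first case and projective in the second. Write $V_z$ for the representation attached to $z\in\mathcal X_D$. After an unramified twist, $\det V_z$ is the $(-k)$-th power of the cyclotomic character times a character of finite order, and we assume this.

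\begin{theorem}\label{B}
There is an absolute constant $p_0$ such that the following holds for all $p\geq p_0$, all $k\geq2$ and all $D$ as above. There is a dense subset $\mathcal U\subset\mathcal X_D(\Qb)$ such that $\mathcal U\cap\mathcal X_D(E')$ is open for every finite extension $E'$ of $E$, and $V_z$ is geometric for every $z\in\mathcal U$.
\end{theorem}

Both results follow from Theorem \ref{main}, which holds in any rank. It says that occurring in the cohomology of a Kuga variety over a suitably marked curve is an open condition on the filtration. The crystalline families of \cite{Dou} are treated in Corollary \ref{cris}.

We do not settle the local Fontaine--Mazur problem in full. Our neighbourhoods depend on $f$, $K$ and $E$, so we do not show that $\mathcal U$ is everything. We also do not realize arbitrary Weil numbers or non-parallel weights. The restriction on $p$ in Theorem \ref{B} comes only from the lifting and modularity theorems \cite{FKP,Pan}, which give the density.

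The closest earlier results concern $k=1$. Volkov \cite{Vol} characterized the Tate modules of abelian varieties over $\Qp$ with tame potentially good reduction, for odd $p$. The variation of filtered modules along the Gauss--Manin connection was exploited by Lawrence and Venkatesh \cite{LV}, and was established in the case of bad reduction by Shimizu \cite{Shi}. We also use the classical sewing of curves along an annulus \cite{Fay}, Scholl's de Rham theory of modular forms \cite{Sch}, and the monodromy of Pochhammer integrals \cite{DM,Kat}.

The idea of the proof is as follows. We replace the modular curve by a cyclic cover branched at many points close to a cusp. This adds a large number of Tate classes to the cohomology and couples them to the old classes. The old classes still form a subquotient if a certain list of functions of the branch points vanishes, and the length of the list does not depend on the number of branch points. At a symmetric configuration these functions almost vanish. We show that they have independent differentials there, jointly with the coordinates of the filtration on the subquotient. Newton's method then makes the former vanish and gives the latter any small value. The resulting family is $\Qp$-analytic and the subquotient is not flat along it, so there is no conflict with Griffiths transversality.

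The remainder of this section collects known facts. Section \ref{surf} introduces the representations which we deform. Section \ref{model} describes the added Tate classes, and Section \ref{sym} proves the independence of the differentials. In Section \ref{glue} we compute the filtered module of the cyclic cover, and in Section \ref{proof} we prove the openness theorem. Theorems \ref{A} and \ref{B} are deduced in Section \ref{cons}.

\subsection{Filtered modules and Hyodo--Kato cohomology}\label{HK}

We use the covariant functors $D_{st}$ and $D_{pst}$, the equivalence of \cite{CF}, and the normalization $\log p=0$. Let $D$ be weakly admissible and $D'$ a $(\varphi,N)$-submodule. Suppose that $D'$ carries a filtration which is contained in the induced one and satisfies $t_H(D')=t_N(D')$. Then this filtration is the induced one, and $D'$ corresponds to a subrepresentation.

We need the following form of Hyodo--Kato theory \cite{Bei,CN,BGV}. Let $U$ be a smooth partially proper rigid space over $K$ with finite-dimensional de Rham cohomology. There are $(\varphi,N,G_K)$-modules $H^i_{HK}(U)$ and isomorphisms $H^i_{HK}(U)\otimes\bar K\simeq H^i_{dR}(U)\otimes\bar K$. They are functorial at the level of complexes, compatible with products, and satisfy \'etale descent. In particular, Mayer--Vietoris sequences respect $\varphi$, $N$ and $G_K$. If $U$ is the analytification of an algebraic variety, then $H^i_{HK}(U)$ is $D_{pst}$ of its \'etale cohomology, with the usual de Rham comparison. All our coefficient systems are cut out by projectors from the cohomology of smooth families or pairs, so these facts apply to them.

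Suppose that the Gauss--Manin connection of an algebraic family is trivial on an open polydisc. Restriction from the total space then shows that parallel transport between $K$-points of the polydisc respects $\varphi$, $N$ and $G_K$ (cf.\ \cite{Shi}).

\subsection{Kummer sheaves}\label{kummer}

We fix $k\geq2$ throughout. For an invertible function $x$, let $\cK_x$ be the $(k-1)$-th symmetric power of the Kummer motive $H^1(\Gm,\{1,x\})$. Its de Rham realization is
\[
\mathcal O[s]/s^k,\qquad \nabla=d+s\,dx/x,\qquad \Fil^j=\langle1,s,\dots,s^{k-1-j}\rangle .
\]
Multiplication by $s$ is a morphism $\cK_x\to\cK_x(-1)$. We have $\cK_{x^w}\simeq\cK_x$ for $w\geq1$, and $\cK_{\zeta x}=\cK_x$ for a root of unity $\zeta$. Up to a Tate twist, $\cK_{ax}$ is the tensor product of $\cK_a$ and $\cK_x$ over the algebra generated by $s$. For $a\in K^\times$ the representation $\cK_a$ is semistable. Frobenius acts by $p^{k-1-i}$ on $\exp(\pm s\log a)s^i$, and $N$ is a fixed nonzero multiple of $v_p(a)s$.

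The cohomology of a Tate curve $\Gm/q^{\mathbb Z}$ is the fibre of $1-q^*$ on $R\Gamma(\Gm)$. It maps to the fibre of the difference of the restrictions to the points $1$ and $q$. This identifies $\mathrm{Sym}^{k-1}H^1$ of the Tate curve with $\cK_q$, compatibly with \S\ref{HK}.

Put $\vt=x\,d/dx$. Modulo exact forms, $fs^l\,dx/x\equiv(-\vt)^lf\,dx/x$. Hence the cohomology of $\cK_x$ is computed by the operator $\vt^k$ on functions, and $s$ acts on it as $-\vt$. We write $[f]$ for the class of $f\,dx/x$. The operator $\vt$ is bijective on odd Laurent series, so
\begin{equation}\label{acyclic}
\text{the odd part of the cohomology of $\cK_x$ vanishes on every open annulus $r_1<|x|<r_2$.}
\end{equation}
Here $r_1=0$ and $r_2=\infty$ are allowed.

\section{Representations attached to elliptic surfaces}\label{surf}

\begin{definition}
A marked surface $\cC$ over $K$ consists of:
\begin{itemize}
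\item a smooth projective geometrically connected curve $C$, with a semistable elliptic curve $\mathcal E$ over it;
\item an involution of the pair $(C,\mathcal E)$;
\item a point $c\in C(K)$ and an analytic coordinate $t$ on an open disc around $c$, such that over this disc $\mathcal E=\Gm/t^{w\mathbb Z}$ with $w>0$ even, and the involution is $(t,z)\mapsto(-t,z)$.
\end{itemize}
\end{definition}

Let $C^\circ$ be the complement of the cusps. We let $V(\cC)$ be the part of $H^1(C^\circ_{\bar K},\mathrm{Sym}^{k-1}H^1(\mathcal E,\Qp))$ on which the involution acts by $-1$, and we let $H$ be its de Rham realization. The representation $V(\cC)$ is a direct summand of $H^k$ of the $k$-dimensional variety $\mathcal E^{k-1}\to C^\circ$.

\begin{definition}
A representation of $G_K$ belongs to the class $\cG_k$ if, over some finite extension of $K$, its underlying $\Qp$-representation is a subquotient of some $V(\cC)$.
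\end{definition}

A representation embeds in the induction of its restriction to an open subgroup. So every member of $\cG_k$ is a subquotient of $H^k$ of a smooth $k$-dimensional variety over $K$.

\begin{theorem}\label{main}
Let $\cC$ be a marked surface. After a finite extension of $K$, the representation $V(\cC)$ is semistable and the following holds. Equip $D_{st}(V(\cC))$ with any filtration which has the type of the Hodge filtration and is sufficiently close to it. The result is the filtered module of a subquotient of $V(\cC')$, for some marked surface $\cC'$ over $K$.
\end{theorem}

\subsection{Expansions at the marked cusp}

Let $\cV$ be the canonical extension to $C$ of $\mathrm{Sym}^{k-1}H^1_{dR}(\mathcal E)$, and let $\Omega$ be the sheaf of differentials with logarithmic poles at the cusps. A \emph{top form} is a section of $\Fil^{k-1}\cV\otimes\Omega$. For $1\leq j\leq k$ put
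\[
\cF^j=\mathrm{coker}\bigl(\nabla:\Fil^j\cV\to\Fil^{j-1}\cV\otimes\Omega\bigr).
\]
Away from the finitely many zeros of the Kodaira--Spencer map, none of which is a cusp, $\cF^j$ is the sheaf of top forms. At such a zero it embeds in the sheaf of meromorphic top forms, because a meromorphic section of $\cV$ with holomorphic derivative is holomorphic. The map $\nabla$ above is injective. By \cite{Zuc} we therefore have $\Fil^0H=H$, and $\Fil^jH$ is the odd part of $\Gamma(C,\cF^j)$ for $1\leq j\leq k$.

\begin{notation}
The letter $\mu$ always denotes a positive odd integer, and $\nu$ a negative odd integer. We call them \emph{modes}. Near $c$ we identify $\cV$ with $\cK_t$, and we identify a top form $h(t)\,dt/t$ with its expansion $h(t)$. Thus $h\in\Fil^1H$ is a series $\sum h_\mu t^\mu$. We fix a splitting $\Fil^1H=I_1\oplus\dots\oplus I_k$ of the filtration, a basis of each $I_j$, and a complement $H'$ of $\Fil^kH$ in $H$.
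\end{notation}

\begin{lemma}\label{span}
For each $\nu$ there is a unique odd top form $\Omega_\nu=t^\nu+\sum_\mu G_{\mu\nu}t^\mu$ on $C\setminus\{c\}$ whose class $y_\nu$ lies in $H'$. The classes $y_\nu$ span $H'$.
\end{lemma}

\begin{proof}
The line bundle of top forms has degree greater than $2g(C)-2$, so every polar part at $c$ occurs. The global odd top forms are $\Fil^kH$. This gives existence and uniqueness.

Every class in $H$ is represented by a section of $\cV\otimes\Omega$ on the affine curve $C\setminus\{c\}$. By the formal Poincar\'e lemma we may subtract an exact form so that this section vanishes to high order at the zeros of the Kodaira--Spencer map. Dividing repeatedly by that map, we reduce it modulo exact forms to a top form on $C\setminus\{c\}$. Its odd part is a combination of the $\Omega_\nu$ and an element of $\Fil^kH$.
\end{proof}

For $1\leq j\leq k$ let $\mathcal R_j$ be the following list of functions of $(\nu,\mu)$:
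\begin{equation}\label{list}
\nu^l\mu^{-l-1}\quad(k-j\leq l\leq k-2),\qquad\qquad \frac{(\nu/\mu)^{k-j}}{\nu-\mu}.
\end{equation}

\begin{lemma}\label{L}
There are an integer $L$ and a set $\mathcal N$ of modes $\nu>-L$ with the following properties.
\begin{enumerate}
\item[(1)] The classes $y_\nu$, $\nu\in\mathcal N$, form a basis of $H'$.
\item[(2)] For each $\nu\in\mathcal N$, the vectors $\bigl(h_\mu\,\rho(\nu,\mu)\bigr)_{\mu<L}$ are linearly independent. Here $j$ runs from $1$ to $k$, $h$ runs over the basis of $I_j$, and $\rho$ runs over $\mathcal R_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\mathcal N$ by Lemma \ref{span}. It suffices to prove (2) with no bound on $\mu$. Multiplying a relation by $\mu^{k-1}(\nu-\mu)$ gives $\sum_hP_h(\vt)h=0$, with polynomials $P_h$ and $\vt=t\,d/dt$. The members of $\mathcal R_j$ are linearly independent rational functions of $\mu$, so it is enough to show that every $P_h$ is zero.

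Put $q=t^w$. Each $h$ is algebraic over $K(E_4(q),E_6(q))$ and has weight $k+1$. By Ramanujan's differential equations, $\vt^lh$ is a polynomial of degree $l$ in $E_2(q)$ over the algebraic closure of this field. Its leading coefficient is $(w/12)^l(k+1)\cdots(k+l)\,h$. The series $E_2,E_4,E_6$ are algebraically independent \cite{Mah}. If some $P_h$ were nonzero, the highest power of $E_2$ would give a linear relation between the basis elements $h$.
\end{proof}

The integer $L$ is unaffected by extension of $K$.

\subsection{Direct sums and modular forms}

\begin{lemma}\label{sums}
\begin{enumerate}
\item[(1)] The class $\cG_k$ is stable under direct sums, and hence under finite extension of coefficients.
\item[(2)] If $f$ is a cuspidal newform of weight $k+1$, then $\rho_f|_{G_K}$ belongs to $\cG_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may enlarge $K$. The maps below are induced by correspondences, so their kernels are mixed Hodge structures of positive weights. Such a structure is zero if its $\Fil^1$ is zero. It is therefore enough to check injectivity on $\Fil^1$.

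(1) Let $\cC_1,\cC_2$ be marked surfaces and $m$ an odd positive integer. Embed their function fields in $K((t))$ by $t_1=t$ and $t_2=t^m$. The two elliptic curves become isogenous Tate curves, and the isogeny commutes with $t\mapsto-t$. Adjoin its field of definition to the compositum of the two function fields. We obtain the function field of a marked surface $\cC$, with elliptic curve pulled back from $\cC_1$, and a map $V(\cC_1)\oplus V(\cC_2)\to V(\cC)$. On $\Fil^1$ it sends $(h_1,h_2)$ to $h_1(t)+\mathrm{const}\cdot h_2(t^m)$, with a nonzero constant. This is injective once $m$ exceeds the order of vanishing of every nonzero $h_1$.

(2) Let $M_0\geq5$ be a multiple of the level. Let $C$ be the modular curve of $\Gamma_1(2M_0)\cap\Gamma(2)$, with the elliptic curve pulled back from $X_1(2M_0)$. The involution $z\mapsto z+1$ and the coordinate $t=e^{\pi iz}$ make it a marked surface $\cC$. Pull back from $X_1(M_0)$ along $z\mapsto z/2$ and project to the odd part. This sends $f=\sum a_nq^n$ to a nonzero multiple of $\sum_{n\text{ odd}}a_nt^n$. By strong multiplicity one, the images of the Galois conjugates of $f$ are linearly independent. So the $p$-adic realization of the motive of $f$ embeds in $V(\cC)$.
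\end{proof}

\section{The local model}\label{model}

Fix a prime $d\equiv-1\pmod{8p}$. Then $p$ is a square modulo $d$ and $-1$ is not. Let $E_0$ be the field generated over $\Qp$ by the $d$-th roots of unity, and assume that $E_0\subset K$.

Let $\alpha=(a_i,b_i)_{1\leq i\leq n}\in K^{2n}$, with the $a_i^2,b_i^2$ distinct and nonzero. Consider the cyclic cover
\begin{equation}\label{cover}
y^d=\prod_{i=1}^n\frac{x^2-a_i^2}{x^2-b_i^2}
\end{equation}
of $\Gm$, and let $\chi$ be the tautological $E_0$-valued character of its group. We denote by $B=B(\alpha)$ the part of its $H^1$ with coefficients in $\cK_x\otimes E_0$ which is $\chi$-isotypic and odd under $x\mapsto-x$.

\begin{notation}
The letters $\sigma,\sigma',\tau$ denote embeddings $K\to\Qb$, and $\iota$ denotes an embedding $E_0\to\Qb$. We often compute in the $(\sigma,\iota)$-component of a $K\otimes E_0$-module and omit the indices. In that component the $\chi$-part of the functions is generated by $u=y^m$, where $0<m<d$ is congruent to a power of $p$. We put $e=m/d$. For fixed $\sigma$, different $\iota$ give different values of $e$, and no two values add up to $1$.
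\end{notation}

\subsection{The filtration}

Let $\cM$ be the space of odd functions $uR(x)$, with $R$ rational and regular outside $0,\infty,\pm a_i,\pm b_i$. Then $B_{dR}=\cM/\vt^k\cM$. We expand functions at infinity on the branch where $y\to1$, and write $f=\sum f_\mu x^\mu+\sum f_\nu x^\nu$. The two sums are the \emph{positive} and \emph{negative parts} of $f$.

For $m\geq0$ let $\widetilde\cM_m$ consist of the $f\in\cM$ which vanish at $0$ and have order greater than $-1-m$ at every branch point. Let $\cM_m\subset\widetilde\cM_m$ consist of those with zero positive part. With $P=\prod(x^2-a_i^2)$ we have
\begin{equation}\label{M0}
\cM_0=\{\,xR(x^2)\,u/P\ :\ R\text{ a polynomial of degree}<n\,\},
\end{equation}
and $\widetilde\cM_0$ is given by the same formula with no bound on the degree.

For $m\geq1$, leading coefficients at the $a_i$ and $b_i$ identify $\cM_m/\cM_{m-1}$ with a sum of $2n$ lines. The operator $\vt$ is injective from $\cM_0$ to $\cM_1/\cM_0$, and bijective between the later graded pieces. It is also bijective on $\cM/\bigcup\cM_m$. So $B_{dR}$ is free modulo $\vt^k$ on $n$ generators from $\cM_0$ and $n$ further generators from $\cM_1$. In particular $\cM_{k-j}$ injects into $B_{dR}$ for $1\leq j\leq k$, and we call its image $\Fil^j$.

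\subsection{Frobenius and the monodromy operator}

We say that $\alpha$ is \emph{paired} if $|a_i|\leq1$ for all $i$, and there are pairwise disjoint open discs $\pm D_i$, not containing $0$, with $a_i,b_i\in D_i$.

\begin{proposition}\label{tate}
Let $\alpha$ be paired.
\begin{enumerate}
\item[(1)] $B$ is semistable, and $D_{st}(B)=K_0\otimes_{\Qp}T$, where $T=T_0\oplus\dots\oplus T_k$ and $T_j$ is an $E_0$-space on which $\varphi=p^j$. The operators $\vt$ and $N$ commute and have degree $-1$.
\item[(2)] $T$ is free over $E_0[\vt]/\vt^k$ on $T_k\oplus Y$ for a subspace $Y\subset T_{k-1}$, and $\dim T_k=\dim Y=n$. Put $Z=T_{k-1}$ and $X=\vt T_k$, so that $Z=X\oplus Y$.
\item[(3)] If $k\geq3$, then $N=\vt N_1$ on $Z$, where $N_1\in\mathrm{End}(Z)$ preserves $Y$. Each of $Y$ and $Z/Y$ is a sum of lines indexed by $i$, on which $N_1$ acts by $c_0v_p(a_i)$. Here $c_0\neq0$ is a constant.
\item[(4)] Replacing $\cK_x$ by $\cK_{\eta x}$, with $\eta$ a power of $p$, replaces $N$ by $N+c_0v_p(\eta)\vt$ and changes nothing else.
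\end{enumerate}
\end{proposition}

\begin{proof}
Let $U$ be the complement in $\Gm$ of the closed discs of radius $|a_i-b_i|$ around the $\pm a_i$, and put $R_i=U\cap D_i$. The cover is split over $U$ by the binomial series. On $D_i$ the connection $\cK_x$ is trivial. The inverse image of $D_i$ is the complement of $d$ closed discs in a projective line. So its $\chi$-part has no $H^0$, and its $H^1$ maps isomorphically to $H^1(R_i)$. By (\ref{acyclic}) for $\Gm$, the odd part of the cohomology of $U$ has no $H^0$, and its $H^1$ is $\bigoplus_iH^1(R_i)$. The Mayer--Vietoris sequence therefore gives an exact sequence of $(\varphi,N,G_K)$-modules, compatible with $\vt$:
\[
0\longrightarrow\bigoplus_i\cK_{a_i}\longrightarrow B\longrightarrow\bigoplus_i\cK_{a_i}(-1)\longrightarrow0 .
\]
Inertia acts through a finite group and trivially on both ends, so it acts trivially. Let $Y$ be the part of the submodule on which $\varphi=p^{k-1}$. Let $T_k$ be the part of $B$ on which $\varphi=p^k$; it maps isomorphically to the same part of the quotient. These two spaces generate $B$ freely modulo $\vt^k$. All assertions now follow from \S\ref{kummer}.
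\end{proof}

The map $\vt^l:Z\to T_{k-1-l}$ is bijective for $l\leq k-2$. By \S\ref{HK}, the graded space $T$ and the operators $\vt,N$ are flat when $\alpha$ moves in a small polydisc. We use the same letters for their extensions of scalars.

\subsection{Normalized functions and their derivatives}\label{normal}

We say that $\alpha$ is \emph{regular} if $B_{dR}=\Fil^j\oplus T_{<j}$ for all $j$. Assume this. For $b\in T_j$ with $j\geq1$, let $\gamma(b)\in\cM_{k-j}$ be the unique function whose class $g(b)$ is congruent to $b$ modulo $T_{<j}$. Let $g$ be the identity on $T_0$. By uniqueness, $\gamma(\vt b)=\vt\gamma(b)$ for $j\geq2$, and $g$ commutes with $\vt$. Define $g_m\in\mathrm{End}(Z)$ for $1\leq m\leq k-2$, and linear forms $\lambda_\nu$ on $Z$, by
\[
g(z)\equiv z+\sum_{m=1}^{k-2}\vt^mg_m(z)\pmod{T_0},\qquad\gamma(z)=\sum_\nu\lambda_\nu(z)x^\nu .
\]

Let $\omega_\mu\in\widetilde\cM_0$ be the unique function with positive part $x^\mu$ and class in $T_{<k}$. Then $(\vt-\mu)\omega_\mu$ lies in $\cM_1$ and has class in $T_{<k}$. So there is $v_\mu\in Z$ with
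\begin{equation}\label{v}
(\vt-\mu)\omega_\mu=\gamma(v_\mu).
\end{equation}
Taking classes and coefficients, we get
\begin{equation}\label{omega}
g^{-1}[\omega_\mu]=-\sum_{l\geq0}\mu^{-l-1}\vt^lv_\mu,\qquad(\omega_\mu)_\nu=\frac{\lambda_\nu(v_\mu)}{\nu-\mu}.
\end{equation}

The map $\gamma$ identifies $Z$ with $\cM_1/\cM_0$, which is a sum of $2n$ lines. Let $\pi_i=\ee_i\otimes\ee_i^*$ be the projector onto the line of $a_i$, where $\ee_i^*$ is the leading coefficient at $a_i$. Put $\partial_i=-a_i\,\partial/\partial a_i$.

\begin{lemma}\label{der}
With $g_0=1$, we have
\[
\partial_ig_m=g_{m-1}\pi_i,\qquad\partial_i\lambda_\nu=\nu\,\lambda_\nu\pi_i,\qquad\partial_iv_\mu=-\mu\,\pi_iv_\mu .
\]
\end{lemma}

\begin{proof}
The operator $\partial_i$ commutes with $\vt$ and induces the Gauss--Manin connection. At $a_i$ it has the same effect on leading terms as $\vt$, and it does not raise the order of the pole at the other $a_{i'}$ or at any $b_{i'}$. For a flat $z\in Z$, the function $\partial_i\gamma(z)-\vt\gamma(\pi_iz)$ therefore lies in $\cM_1$. Its class lies in $T_{<k-1}$, so it is zero. This gives the first two formulas.

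Similarly, $\partial_i\omega_\mu-\gamma(\pi_iv_\mu)$ lies in $\cM_0$ and has class in $T_{<k}$, so it is zero. Differentiating (\ref{v}) now gives $(\vt-\mu)\gamma(\pi_iv_\mu)=\vt\gamma(\pi_iv_\mu)+\gamma(\partial_iv_\mu)$, which is the third formula.
\end{proof}

\section{Symmetric configurations}\label{sym}

Fix an integer $M\geq2$ and a prime $\ell\equiv-1\pmod{8p\,M!}$. By quadratic reciprocity, $p$ and all positive integers less than $M$ are squares modulo $\ell$, and $-1$ is not. Assume that $K$ contains the $\ell$-th roots of unity.

We say that $\alpha$ is \emph{symmetric} if $n=r\ell$ and its pairs are $(\zeta a_i,\zeta b_i)$, for $1\leq i\leq r$ and $\zeta^\ell=1$. The rotations $x\mapsto\zeta x$ then act on $B$ and respect all the structures of Section \ref{model}. We index the characters of the group of rotations by $\psi\in\mathbb Z/\ell$. At an embedding $\sigma$, the monomial $x^m$ has character $mp^a$, where $a$ depends on $\sigma$. Hence:
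\begin{equation}\label{orth}
\begin{gathered}
\text{at every embedding, a mode $\mu<M$ has a square character,}\\
\text{and a mode $\nu>-M$ has a non-square character.}
\end{gathered}
\end{equation}
At a fixed embedding, distinct modes in this range have distinct characters.

A \emph{word} is a possibly empty monomial $W$ in the noncommuting letters $g_{m,\tau}$, of degree $m\geq1$, and $N_1$, of degree $1$. For each $\iota$ we consider the functions
\begin{equation}\label{kappa}
\kappa(\nu,\sigma';W;\mu,\sigma)=\lambda_{\nu,\sigma'}\bigl(Wv_{\mu,\sigma}\bigr),\qquad\deg W\leq k-2 .
\end{equation}
They make sense because all the embeddings of $K$ share the flat space $T\otimes_{E_0,\iota}\Qb$. They are analytic in the variables $\tau(\alpha)$. We write $\partial_{i,\tau}$ for $\partial_i$ in the variable $\tau(a_i)$. It acts by Lemma \ref{der} on the objects with index $\tau$, and kills the others.

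\begin{proposition}\label{trans}
If $r$ is large in terms of $k$, $M$ and $[K:\Qp]$, there is a paired, regular, symmetric $\alpha_0\in K^{2n}$ with the following property. At $\alpha_0$, the functions (\ref{kappa}), for all $\iota$ and all $|\mu|,|\nu|<M$, have linearly independent differentials on the space of all configurations.
\end{proposition}

We need a lemma on monodromy. Put $R=\Qb[\vt]/\vt^k$. For symmetric $\alpha$, each component $B_{\sigma,\iota,\psi}$ is a free $R$-module of rank $2r$.

\begin{lemma}\label{mono}
Fix $\sigma$ and let $r\geq2$. The differential Galois group of $\bigoplus_{\iota,\psi}B_{\sigma,\iota,\psi}$, over the variety of symmetric configurations, contains $\prod_{\iota,\psi}SL_{2r}(R)$.
\end{lemma}

\begin{proof}
The connection has regular singularities, so we may work over $\mathbb C$ with the Zariski closure of the monodromy group. Use the coordinate $x^{2\ell}$, and put $A_i=a_i^{2\ell}$ and $B_i=b_i^{2\ell}$. Then $B_{\sigma,\iota,\psi}$ is $H^1$ of a local system of free $R$-modules of rank one. Its exponents are $e$ at each $A_i$, $-e$ at each $B_i$, and $\pm(\beta+s')$ at $0$ and $\infty$. Here $s'$ generates the maximal ideal of $R$, and $2\ell\beta$ is an odd integer. The pair $(e,\beta\bmod1)$ determines $(\iota,\psi)$.

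Up to finite index, the fundamental group is the pure braid group of the points $0,A_i,B_i$. We use the standard properties of this Pochhammer system \cite{DM}. Its reduction $\bar B$ modulo $\vt$ is irreducible, since no exponent is an integer. The twist around two points acts as a nontrivial pseudo-reflection, with determinant $\exp(2\pi i\cdot\text{sum of the two exponents})$. These twists generate the group.

The identity component acts semisimply on $\bar B$ and contains a transvection, namely the twist around $A_1,B_1$. Its isotypic components are permuted transitively, so they all have dimension at least two. A pseudo-reflection cannot move such a component, so there is only one. Its multiplicity is one because of the transvection. Thus the identity component is irreducible. It is normalized by the twist around $A_1,A_2$, a pseudo-reflection of determinant $\exp(4\pi ie)\neq\pm1$. By \cite[Thm.~1.4]{Kat} it contains $SL(\bar B)$.

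Suppose that the reduction for $(e,\beta)$ is isomorphic, up to a character, to the reduction for $(e',\beta')$ or to its dual. The character is trivial, because the generators are pseudo-reflections in dimension at least three. The twist around $A_1,A_2$ excludes the dual, since $e+e'\neq1$, and it gives $e=e'$. The twist around $0,A_1$ then gives $\beta\equiv\beta'$. By the Goursat--Kolchin--Ribet lemma \cite[Prop.~1.8.2]{Kat}, the group modulo $\vt$ contains $\prod SL(\bar B)$.

By the Levi--Malcev theorem we may now assume that the Lie algebra contains the constant subalgebra $\bigoplus\mathfrak{sl}(\bar B)$. Its isotypic part for one factor is $\mathfrak{sl}(\bar B)\otimes R'$, and taking brackets shows that $R'$ is a subalgebra of $R$. The Lie algebra also contains the logarithm of the unipotent part of the twist around $0,A_1$. Since $e+\beta\notin\mathbb Z$, this logarithm is, in each factor, $2\pi is'$ times an idempotent of rank one. So $R'$ contains a generator of the maximal ideal, and $R'=R$.
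\end{proof}

\begin{proof}[Proof of Proposition \ref{trans}]
\emph{Step 1: reduction to a condition of general position.} We shall find $\alpha_0$ such that, for every $\tau$,
\begin{equation}\label{marked}
\text{the vectors }\ \Bigl(\lambda_{\nu,\sigma'}(W'\ee_{i,\tau})\cdot\ee^*_{i,\tau}(W''v_{\mu,\sigma})\Bigr)_{1\leq i\leq r}\ \text{ are linearly independent.}
\end{equation}
Here $\iota,\sigma,\sigma'$ are arbitrary, $|\mu|,|\nu|<M$, and $W',W''$ have degree at most $k-2$. The number of these vectors does not depend on $r$.

This suffices. Take a nontrivial linear relation between the differentials, and a term $\kappa(\nu,\sigma';W;\mu,\sigma)$ in it with $\deg W$ maximal. Evaluate the relation on the $\partial_{i,\sigma}$ for $i\leq r$. By Lemma \ref{der} we get a relation between the vectors (\ref{marked}) with $\tau=\sigma$. Differentiating a letter lowers the total degree. So the vector with the indices of our term and with $(W',W'')=(W,\varnothing)$ arises from that term only. It arises with the factor $\nu-\mu$ if $W=\varnothing$ and $\sigma=\sigma'$, and with the factor $-\mu$ otherwise. Both factors are nonzero, which contradicts (\ref{marked}).

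\emph{Step 2: the periods may be chosen freely.} Start with a paired symmetric configuration in which $v_p(a_1),\dots,v_p(a_r)$ are distinct. On a small polydisc of symmetric configurations around it we have the period isomorphisms
\[
\Pi_{\sigma,\iota,\psi}:B_{\sigma,\iota,\psi}\longrightarrow T_{\iota,\psi}.
\]
The definitions of \S\ref{normal} make sense for an arbitrary tuple $\Pi$ of $R$-linear isomorphisms. Regularity and (\ref{marked}) are Zariski open conditions on the pair $((\sigma(\alpha))_\sigma,\Pi)$.

An analytic function of the variables $\sigma(\alpha)$ which vanishes at all $K$-points of the polydisc is zero. So the Zariski closure of the pairs which actually occur is irreducible, and by Lemma \ref{mono} it is stable under $\prod_{\sigma,\iota,\psi}SL_{2r}(R)$.

Multiplying one $\Pi_{\sigma,\iota,\psi}$ by an element of $R^\times$ rescales the vectors and linear forms in that component. It also adds to each $g_{m,\sigma}$ a combination of the $g_{m',\sigma}$ with $0\leq m'<m$. This changes the family (\ref{marked}) by an invertible triangular substitution. Since $GL_{2r}(R)=R^\times SL_{2r}(R)$, it is enough to satisfy (\ref{marked}) for one $\tau$ at a time, with a regular tuple $\Pi$ of our choice.

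\emph{Step 3: the effect of changing $\Pi$.} We work in one component $(\sigma,\iota,\psi)$. By (\ref{M0}), the $\psi$-part of $\widetilde\cM_0$ consists of the functions $x^{m_0}Q(x^{2\ell})u/P$, for a fixed odd $m_0$ with $0<m_0<2\ell$. Such a function lies in $\cM_0$ exactly when $\deg Q<r$. Its leading coefficients are nonzero multiples of the $Q(A_i)$ and $Q(B_i)$. We deduce the following.
\begin{itemize}
\item The forms $\ee_1^*,\dots,\ee_r^*$ restrict to a basis of $X_\psi^*$, and the vectors $\ee_1,\dots,\ee_r$ project to a basis of $Z_\psi/X_\psi$.
\item If $\mu<M$ has character $\psi$, then $v_\mu\notin X_\psi$, because $\omega_\mu$ has $\deg Q=r$.
\item If $\nu>-M$ has character $\psi$, then $\lambda_\nu$ is nonzero on $X_\psi$, as one sees by taking $\deg Q=r-1$.
\end{itemize}

Both $B_{\sigma,\iota,\psi}$ and $T_{\iota,\psi}$ have $r$ free generators in degree $k$ and $r$ in degree $k-1$. So there is an isomorphism $\Pi^\circ$ which takes $\Fil^j$ to $T_{\geq j}$ for all $j$. Mark the objects defined by it with $\circ$. Consider
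\[
\Pi=g\,p_0\,(1+p_1)\,\Pi^\circ ,
\]
where $g,p_0,p_1$ are $R$-linear, $g-1$ lowers degrees, $p_0$ is invertible of degree $0$, and $p_1$ has degree $1$. By freeness we may prescribe arbitrarily the matrices $g_m$, the restriction of $p_0$ to an automorphism of $Z_\psi$ preserving $X_\psi$, and the map $\vt p_1:Z_\psi/X_\psi\to X_\psi$. On $Z_\psi$ we have $\gamma=\gamma^\circ(1-p_1)p_0^{-1}$, and $\omega_\mu=\omega_\mu^\circ+\mu^{-1}\gamma^\circ(p_1v_\mu^\circ)$. Hence
\[
\ee_i=p_0\ee_i^\circ,\qquad\ee_i^*=\ee_i^{*\circ}p_0^{-1},\qquad v_\mu=p_0(1+\mu^{-1}\vt p_1)v_\mu^\circ,\qquad\lambda_\nu=\lambda_\nu^\circ(1-\nu^{-1}\vt p_1)p_0^{-1}.
\]
At most one mode in our range belongs to the component. So, independently of the $g_m$, we can make $v_\mu$ any vector outside $X_\psi$, or $\lambda_\nu$ any form which is nonzero on $X_\psi$. Moreover, for any $\xi:Z_\psi/X_\psi\to X_\psi$, we can replace $p_0$ by $(1+\xi)p_0$ and adjust $p_1$ so that this $v_\mu$ or $\lambda_\nu$ does not change. This replaces $\ee_i$ by $(1+\xi)\ee_i$ and $\ee_i^*$ by $\ee_i^*(1-\xi)$.

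\emph{Step 4: choice of $\Pi$.} Fix $\iota$ and a square $\psi$. Consider the formal expressions $W''v_{\mu,\sigma}$ of character $\psi$. Call such an expression a \emph{head} if it does not begin with $N_1$. Every expression is uniquely of the form $N_1^az$, with $z$ a head and $a\leq k-2$.

By Proposition \ref{tate}, $N_1$ has $r$ distinct eigenvalues on $Y_\psi$. Assign to each head the sum of $k$ vectors from an eigenbasis, using disjoint sets for different heads. This is possible for large $r$. (For $k=2$ there are no letters, and any basis will do.) By the Vandermonde determinant, the resulting vectors $N_1^az$ are linearly independent. We can therefore define the $g_{m,\sigma}$ on them so that each head takes its assigned value. By Step 3, these matrices and vectors come from some $\Pi$.

The vectors $W''v_{\mu,\sigma}$ are now independent modulo $X_\psi$. Varying $\xi$ at the embedding $\tau$, we can give the numbers $\ee^*_{i,\tau}(W''v_{\mu,\sigma})$ arbitrary values.

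For a non-square $\psi$ we argue in the same way in $(Z_\psi/Y_\psi)^*$. This makes the forms $\lambda_{\nu,\sigma'}W'$ independent on $X_\psi$. We can then give the numbers $\lambda_{\nu,\sigma'}(W'\ee_{i,\tau})$ arbitrary values.

By (\ref{orth}), all these choices take place in different components. So the vectors (\ref{marked}) are the values of distinct quadratic monomials at $r$ points which we may choose freely. For large $r$ we can make them linearly independent.
\end{proof}

\section{The filtered module of a cyclic cover}\label{glue}

We return to the marked surface $\cC$ of Theorem \ref{main}. We make our choices in the following order.
\begin{enumerate}
\item Take $L$ as in Lemma \ref{L}, and put $M=4L+1$.
\item Choose the primes $d$ and $\ell$.
\item Enlarge $K$ so that it contains the $d\ell$-th roots of unity and $V(\cC)$ is semistable.
\item Choose $r$ and $\alpha_0$ by Proposition \ref{trans}.
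\item Choose a small closed polydisc $\mathbb D$ around $\alpha_0$, in the space of all configurations, on which $\alpha$ is paired and regular and $T$ is flat.
\end{enumerate}
Finally, $\eta$ will be a large power of $p$. Implied constants are independent of $\eta$ and of $\alpha\in\mathbb D$.

\subsection{The $(\varphi,N)$-module}

Put $t=\eta x$. Equation (\ref{cover}) defines a cyclic cover of the coordinate disc around $c$, which is split where $|t|>|\eta|$. Glue it to the split cover of $C\setminus\{|t|\leq|\eta|\}$. By rigid GAGA we obtain a cyclic cover $C'\to C$ of projective curves. The involution lifts by fixing $y$, and the points above $c$ are rational and unramified. So $C'$ underlies a marked surface $\cC'$ over $K$.

Let $V^\sharp$ be the $\chi$-part of $V(\cC')\otimes E_0$, and let $H^\sharp$ be its de Rham realization. As a $\Qp$-representation, $V^\sharp$ is a direct summand of $V(\cC')$.

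\begin{lemma}\label{sum}
The representation $V^\sharp$ is semistable, and as a $(\varphi,N)$-module
\[
D_{st}(V^\sharp)=\bigl(D_{st}(V(\cC))\otimes E_0\bigr)\oplus(K_0\otimes T).
\]
The monodromy operator on $T$ is $N_\eta=N+c_0v_p(\eta)\vt$.
\end{lemma}

\begin{proof}
Cover $C^\circ$ by the complement of $\{|t|\leq|\eta|\}$ and the punctured coordinate disc. By (\ref{acyclic}), the intersection contributes nothing. For the same reason, the first open set has the same odd cohomology as $C^\circ$. The second has the same odd cohomology as the local model with coefficients in $\cK_{\eta x}$. Now apply \S\ref{HK} and Proposition \ref{tate}.
\end{proof}

\subsection{The filtration}

We construct sections of the sheaves $\cF^j$ of $C'$ by matching expansions on an annulus. At a branch point, the $\chi$-part of the holomorphic differentials of $C'$ consists of those of order greater than $-1$ in $x$. So, by \S\ref{kummer}, over the coordinate disc the $\chi$-part of $\cF^j$ is given by the local conditions which define $\widetilde\cM_{k-j}$.

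Let $h=\sum h^{(j)}$ with $h^{(j)}\in I_j$, and let $b\in T_1\oplus\dots\oplus T_{k-1}$. For a sequence $(\phi_\mu)$ put
\[
f=\gamma(b)+\sum_{j,\mu}h^{(j)}_\mu\eta^\mu(\vt/\mu)^{k-j}\omega_\mu+\sum_\mu\phi_\mu\omega_\mu,\qquad F=h+\sum_\nu f_\nu\eta^{-\nu}\Omega_\nu .
\]
The inner function $f$ and the outer form $F$ have the same negative part. Their positive parts agree exactly when
\begin{equation}\label{match}
\phi_\mu=\sum_\nu\eta^{\mu-\nu}G_{\mu\nu}f_\nu\qquad\text{for all }\mu .
\end{equation}

All the fixed data grow at most exponentially in the modes. For $\Omega_\nu$, $G_{\mu\nu}$ and $y_\nu$, apply the open mapping theorem to the map which takes a top form outside a fixed disc around $c$ to its polar part. The function $\omega_\mu$ is, up to an element of $\cM_0$, the product of $u/P$ with the polynomial part of $x^\mu P/u$. Its class is found by removing the positive modes one at a time, and the denominators involved divide $(\mu!)^k$. This bounds $\omega_\mu$, $v_\mu$ and $\lambda_\nu$ exponentially, uniformly on $\mathbb D$.

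For small $|\eta|$, equation (\ref{match}) is therefore solved by iteration, with $|\phi_\mu|\leq(C_1|\eta|)^\mu$ and $|f_\nu|\leq C_1^{|\nu|}$ for a constant $C_1$. The series $f$ converges for $|t|$ below a fixed bound, and $F$ converges for $|t|$ above a fixed multiple of $|\eta|$. So they glue to a meromorphic top form on $C'$. In the decomposition of Lemma \ref{sum}, its class is
\begin{equation}\label{class}
\Bigl(h+\sum_\nu f_\nu\eta^{-\nu}y_\nu,\ [f]\Bigr)\ \in\ (h+H')\times T_{<k}.
\end{equation}
This class is linear in $(h,b)$. It lies in $\Fil^jH^\sharp$ if $h\in\Fil^jH$ and $b\in T_{\geq j}$.

For $h=0$ we have $[f]=g(b)+O(|\eta|)$. Hence, for every $j$, the map which sends $b\in T_j\oplus\dots\oplus T_{k-1}$ to the projection of $[f]$ on this space is invertible. Inverting these maps, we obtain from (\ref{class}) classes
\begin{align}
\bigl(\Lambda(b),\ \mathsf g(b)\bigr)&\in\Fil^jH^\sharp\quad\text{for }b\in T_j,&&\text{with }\Lambda(b)\in H',\ \ \mathsf g(b)-b\in T_{<j},\label{c1}\\
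\bigl(h+\Delta(h),\ \mathsf g(\mathsf v(h))\bigr)&\in\Fil^jH^\sharp\quad\text{for }h\in I_j,&&\text{with }\Delta(h)\in H',\ \ \mathsf v(h)\in T_{<j}.\label{c2}
\end{align}
In (\ref{c1}) we take $j\leq k-1$, and on $T_0$ we put $\mathsf g=1$ and $\Lambda=0$. The linear maps $\mathsf g,\Lambda,\mathsf v,\Delta$ are analytic in $\alpha\in\mathbb D$. They are given by convergent geometric series in the matrix $G=(G_{\mu\nu})$.

Write $\mathsf v_l$ for the component of $\mathsf v$ in $T_{k-1-l}$. By (\ref{omega}), the terms of these series which do not involve $G$ are as follows, for $z\in Z$, $l\leq k-2$ and $h\in I_j$:
\begin{equation}\label{naive}
\begin{aligned}
\mathsf g&\sim g, &\mathsf v_l(h)&\sim-\sum_\mu\eta^\mu h_\mu\,\mu^{-l-1}\vt^lv_\mu\quad(l\geq k-j),\\
\Lambda(\vt^lz)&\sim\sum_\nu\eta^{-\nu}\nu^l\lambda_\nu(z)\,y_\nu,\qquad&\Delta(h)&\sim\sum_{\mu,\nu}\eta^{\mu-\nu}h_\mu\frac{(\nu/\mu)^{k-j}}{\nu-\mu}\,\lambda_\nu(v_\mu)\,y_\nu .
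\end{aligned}
\end{equation}

\section{The weakly admissible subquotient}\label{proof}

For a word $W$, let $\mathsf W$ be the operator on $T_{<k}$ obtained by the following substitutions. Replace $N_1$ by $N_\eta$, and replace $g_{m,\tau}$ by the component of degree $-m$ of $\mathsf g_\tau$. We call \emph{obstructions} the vectors
\begin{equation}\label{obs}
\Lambda_{\sigma'}\,\mathsf W\,\mathsf v_{l,\sigma}(h)\in H'_{\sigma'} .
\end{equation}
Here $\iota,\sigma,\sigma',j$ are arbitrary, $h$ runs over the basis of $I_j$, $l\geq k-j$, and $l+\deg W\leq k-2$.

\begin{proposition}\label{subq}
Let $\alpha\in\mathbb D(K)$ and let $|\eta|$ be small. If all obstructions vanish at $\alpha$, then $V^\sharp$ has a subquotient whose $(\varphi,N)$-module is $D_{st}(V(\cC))\otimes E_0$ and whose filtration is $(1+\Delta)(\Fil^jH\otimes E_0)$ for $j\geq1$.
\end{proposition}

\begin{proof}
Let $S\subset T_{<k}$ be the smallest graded $N_\eta$-stable $E_0$-subspace such that $K\otimes S$ is stable under $\mathsf g$ and contains the image of $\mathsf v$. Over $\Qb$ it is spanned by the vectors obtained from the $\mathsf v_{l,\sigma}(h)$ by applying $N_\eta$ and the components of the $\mathsf g_\tau$. Indeed, that span is stable under $\mathrm{Gal}(\Qb/\Qp)$, which permutes the embeddings. The vanishing of the obstructions therefore says that $\Lambda$ is zero on $K\otimes S$.

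Put $D'=K_0\otimes S$ and $D''=(D_{st}(V(\cC))\otimes E_0)\oplus D'$. Both are $(\varphi,N)$-submodules of $D_{st}(V^\sharp)$. The classes (\ref{c1}) with $b\in K\otimes S$ lie in $D'_K$. They define a filtration of $D'_K$ whose $j$-th graded piece has the rank of $S\cap T_j$, so that $t_H(D')=t_N(D')$. Together with the classes (\ref{c2}), they define a filtration of $D''_K$ with
\[
t_H(D'')=t_H(D_{st}(V(\cC))\otimes E_0)+t_N(D')=t_N(D'').
\]
Both filtrations are contained in the induced ones. By \S\ref{HK} they equal the induced ones, and $D'\subset D''$ correspond to subrepresentations. The quotient has the stated form by (\ref{c2}).
\end{proof}

Let $c_\eta(\alpha)$ be the tuple which consists of all the obstructions and all the $\Delta_\sigma(h)$, for all $\iota$. The group $\mathrm{Gal}(\Qb/\Qp)$ acts semilinearly on the space of such tuples, and it fixes $c_\eta(\alpha)$ when $\alpha\in\mathbb D(K)$. So $c_\eta$ is a $\Qp$-analytic map from $\mathbb D(K)$ to a $\Qp$-form of that space. The coefficients of its power series are bounded independently of $\eta$. Its differential may be studied over $\Qb$, with the $\tau(\alpha)$ as independent variables.

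\begin{proposition}\label{newton}
We have $c_\eta(\alpha_0)=O(|\eta|^M)$. For small $|\eta|$, the differential $dc_\eta(\alpha_0)$ has a right inverse of norm $O(|\eta|^{-2L})$.
\end{proposition}

\begin{proof}
Expand a component of $c_\eta$ by means of the geometric series of Section \ref{glue}. Each term is a chain
\[
h\to\mu_1\rightsquigarrow\nu_1\xrightarrow{\ G\ }\mu_2\rightsquigarrow\nu_2\xrightarrow{\ G\ }\cdots\xrightarrow{\ G\ }\mu_m\rightsquigarrow\nu_m\to y_{\nu_m},
\]
and it carries the factor $\eta^{\sum(\mu_a-\nu_a)}$. Each arrow $\mu\rightsquigarrow\nu$ stands for a function of $\alpha$ which is built from the local model alone. It is obtained from $\omega_\mu$ by taking classes, applying graded projections and the operators $\vt,N,g_\tau,\gamma$, and finally taking the coefficient of $x^\nu$.

At $\alpha_0$ these operations commute with rotations. By (\ref{orth}), every such function with $|\mu|,|\n\u|<M$ therefore vanishes at $\alpha_0$. The chains which contain a mode of absolute value at least $M$ contribute $O(|\eta|^M)$ on all of $\mathbb D$. This proves the first assertion. It also shows that the remaining chains with $m\geq2$ vanish to second order at $\alpha_0$.

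Up to $O(|\eta|^M)$, we may thus compute $dc_\eta(\alpha_0)$ from (\ref{naive}). The differentials of (\ref{obs}) and of $\Delta_\sigma(h)$ become
\begin{align*}
-&\sum_{|\mu|,|\nu|<M}\eta^{\mu-\nu}h_\mu\,\nu^{\deg W}\,\nu^l\mu^{-l-1}\ d\kappa_\eta(\nu,\sigma';W;\mu,\sigma)\ y_\nu,\\
&\sum_{|\mu|,|\nu|<M}\eta^{\mu-\nu}h_\mu\,\frac{(\nu/\mu)^{k-j}}{\nu-\mu}\ d\kappa_\eta(\nu,\sigma;\varnothing;\mu,\sigma)\ y_\nu .
\end{align*}
Here $\kappa_\eta$ is (\ref{kappa}) with $N_1+c_0v_p(\eta)$ in place of $N_1$. The passage from $\kappa$ to $\kappa_\eta$ is a unipotent substitution with bounded entries. So, by Proposition \ref{trans}, any values of the $d\kappa_\eta$ are attained on a tangent vector whose norm is bounded by a constant times theirs.

We give $d\kappa_\eta$ the value $0$ unless $\mu<L$ and $\nu\in\mathcal N$. In the remaining cases we treat $\eta^{\mu-\nu}d\kappa_\eta$ as the unknown. For fixed $\iota,\sigma,\sigma',W$, the coefficients of $y_\nu$ in the expressions above are then linear forms in these unknowns which do not depend on $\eta$. Up to nonzero factors, they are distinct members of the family in Lemma \ref{L}(2), so they are independent. Since $\mu-\nu<2L$, the displayed map has a right inverse of norm $O(|\eta|^{-2L})$. As $M>2L$, the error term does not affect this.
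\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The power series $c_\eta$ has bounded coefficients, and $M>4L$. By Proposition \ref{newton} and Hensel's lemma, $c_\eta(\mathbb D(K))$ contains a neighbourhood of $0$ once $|\eta|$ is small enough. Fix such an $\eta$. For every sufficiently small $K$-linear map $\delta:\Fil^1H\to H'$, there is then an $\alpha\in\mathbb D(K)$ at which all obstructions vanish and $\Delta=\delta\otimes1$.

The map $\delta\mapsto\bigl((1+\delta)\Fil^jH\bigr)_{j\geq1}$ is a submersion at $0$ to the flag variety. Indeed, endomorphisms of $H$ which kill $\Fil^1H$, or take values in $\Fil^kH$, preserve the flag. So every filtration close to the Hodge filtration has this form. By Proposition \ref{subq} it defines a representation $V'$ such that $V'\otimes E_0$ is a subquotient of $V^\sharp$. Hence $V'$ is a subquotient of $V(\cC')$.
\end{proof}

\section{Consequences for two-dimensional representations}\label{cons}

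\subsection{Openness}

\begin{corollary}\label{open}
Let $V$ be an $E$-representation of $G_K$ in $\cG_k$. Every Galois-stable filtration of $D_{pst}(V)$ which has the type of the given one, and is sufficiently close to it, is weakly admissible and defines a representation in $\cG_k$.
\end{corollary}

\begin{proof}
We may forget the action of $E$ and enlarge $K$. So assume that $V=V_2/V_1$ with $V_1\subset V_2\subset V(\cC)$, and that Theorem \ref{main} holds over $K$. A nearby filtration is the image of the given one under an automorphism of $D_{dR}(V)$ close to $1$. Lift this to an automorphism of $H$ which is close to $1$ and preserves $D_{dR}(V_1)$ and $D_{dR}(V_2)$, and apply the lift to the filtration of $H$. By Theorem \ref{main}, the result corresponds to a member of $\cG_k$. The Hodge and Newton invariants of $D_{st}(V_1)$ and $D_{st}(V_2)$ have not changed. So they still define subrepresentations, and their quotient has the required filtration.
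\end{proof}

Theorem \ref{A} follows from this corollary and Lemma \ref{sums}.

\subsection{The crystalline families}

Let $f$ have weight $k+1\geq3$ and level prime to $p$. Let $\alpha,\delta\in E$ be the roots of its Hecke polynomial at $p$, and assume that neither is a unit. Let $K$ have residue degree $f_K$, let $E$ contain the Galois closure of $K$, and assume that $\alpha^{f_K}\neq\delta^{f_K}$. For $\vec x\in(E^\times)^{[K:\Qp]}$, let $D(\vec x)$ be the filtered module with
\[
\varphi=\mathrm{diag}(\alpha,\delta),\qquad\text{jumps }0,k,\qquad\Fil^k=E\cdot(x_\sigma,1)\ \text{ at the embedding }\sigma .
\]
By \cite{Dou} these modules are weakly admissible and irreducible, and their isomorphism classes depend on $[K:\Qp]-1$ parameters. The module $D(\vec1)$ is that of $\rho_f|_{G_K}$. Theorem \ref{A} therefore gives the following.

\begin{corollary}\label{cris}
The crystalline representation attached to $D(\vec x)$ is geometric for all $\vec x$ in a neighbourhood of $\vec1$. In particular, if $K\neq\Qp$, the geometric members of this family are uncountable and Zariski dense.
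\end{corollary}

\subsection{The special and supercuspidal families}

We use two global results. The first is the case of $GL_2$ over $\Q$ of \cite[Thm.~A]{FKP}.

\begin{theorem}[Fakhruddin--Khare--Patrikis]\label{fkp}
There is a constant $p_0\geq5$ such that the following holds for $p\geq p_0$. Let $\bar\rho:G_\Q\to GL_2(\bar{\mathbb F}_p)$ be odd, and irreducible on $G_{\Q(\zeta_p)}$. Let $\epsilon$ be a finitely ramified de Rham character lifting $\det\bar\rho$. Suppose that at $p$ and at every ramified prime we are given a local lift $\rho_v$ with determinant $\epsilon$, and that $\rho_p$ is de Rham with distinct weights.

Then there is a finite extension $E'$ of $\Qp$ such that, for every $m$, $\bar\rho$ has a finitely ramified lift $\rho$ over $\mathcal O_{E'}$ with the following properties. Its determinant is $\epsilon$. Its restriction to $G_{\Qp}$ is potentially semistable, with the Hodge and inertial types of $\rho_p$, and is congruent modulo $p^m$ to a conjugate of $\rho_p$.
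\end{theorem}

The second is the modularity theorem of Kisin, Emerton and Pan, in the form \cite[Thm.~1.0.4]{Pan}. For $p\geq5$, every odd, irreducible, finitely ramified $\rho:G_\Q\to GL_2(\Qb)$ which is de Rham at $p$ with distinct weights comes from a cuspidal newform, up to a Tate twist.

\medskip
\begin{proof}[Proof of Theorem \ref{B}]
Let $\mathcal U$ be the set of $z$ with $V_z\in\cG_k$. By Lemma \ref{sums}(1), this condition does not depend on the coefficient field. By Corollary \ref{open}, $\mathcal U\cap\mathcal X_D(E')$ is open for every $E'$. It remains to approximate a given $z$ by points of $\mathcal U$.

After enlarging the coefficients, choose a lattice in $V_z$ with semisimple reduction. This reduction is either a sum of two characters or induced from the unramified quadratic extension. Choose an imaginary quadratic field $F$ in which $p$ is split or inert accordingly. Characters of finite order can be prescribed at finitely many places. So there is a character $\bar\theta$ of $G_F$ such that $\bar\rho=\mathrm{Ind}\,\bar\theta$ restricts at $p$ to our reduction. We also require $\bar\theta$ to be ramified at exactly one of the two places above some auxiliary split prime. Then $\bar\rho$ is odd, and irreducible on $G_{\Q(\zeta_p)}$.

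By our normalization, $\det V_z$ extends to a global character $\epsilon$ lifting $\det\bar\rho$. Away from $p$ we take as local lifts the induction of the Teichm\"uller lift of $\bar\theta$, twisted so as to have determinant $\epsilon$. Theorem \ref{fkp} and the modularity theorem now give newforms $f_m$ of weight $k+1$, such that $\rho_{f_m}|_{G_{\Qp}}$ converges to $V_z$ over a fixed field $E'$. These representations all have the determinant, Hodge type and inertial type of $V_z$.

By \cite[Thms.~2.5.5 and 2.7.6]{Kis}, the filtered modules form a family over the generic fibre of the potentially semistable deformation ring. So, in suitable bases, the filtered modules of the $f_m$ converge to $(D,z)$. A special or supercuspidal $(\varphi,N,G_{\Qp})$-module is rigid once its determinant and inertial type are fixed. Indeed, a nearby module is again special or supercuspidal, hence is an unramified twist of $D$ by a character close to $1$, and the determinant forces this character to be trivial.

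Since orbit maps are smooth, for large $m$ we can identify the $(\varphi,N,G_{\Qp})$-module of $f_m$ with $D$ by matrices which tend to $1$. Thus $\rho_{f_m}|_{G_{\Qp}}\simeq V_{z_m}$ with $z_m\to z$. By Lemma \ref{sums}(2), every $z_m$ lies in $\mathcal U$.
\end{proof}

\end{document}
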